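\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\An}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{{\sc Infinitely many minimal discs\\ in even-dimensional spheres}}
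\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a rectifiable Jordan curve in a round sphere of even dimension $n\geq 4$ spans infinitely many (possibly branched) minimal discs of pairwise different area, unless it spans an isotropic one. In particular there are infinitely many such discs for a generic smooth curve and for every polygon. We also obtain infinitely many solutions of the Dirichlet problem for harmonic maps from the disc to $S^n$, for all Lipschitz boundary data that have no conformal harmonic extension. For both problems the number of solutions previously known to exist was two.
\end{abstract}

\section{Introduction}

Minimal surfaces spanning a given curve are the critical points of the Dirichlet energy, viewed as a function of both a map and a conformal structure on the domain. Teichm\"uller harmonic map flow uses this description to deform a given surface towards a minimal one. It was introduced by Rupflin and Topping \cite{RT} and adapted to Plateau boundary conditions by Rupflin \cite{R}, see also \cite{RSW}. The present paper concerns a basic question about the underlying variational problem: how many critical points are forced by the topology of the space of surfaces?

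For curves the answer is classical. By the work of Morse and Serre \cite{Se}, any two points of a closed Riemannian manifold are joined by infinitely many geodesics. The model case is the sphere, whose loop space has homology in infinitely many degrees. The discs with given boundary in $S^n$ form a space homotopy equivalent to $\Omega^2S^n$, which has the same property. In two dimensions, however, a min-max sequence can lose energy to bubbles, so all min-max values might be accounted for by a few solutions with more and more spheres attached to them. This does happen for constant boundary data, which admit only the constant harmonic extension \cite{L}.

For the Dirichlet problem with non-constant data, a second solution was found by Brezis and Coron \cite{BC} and by Jost \cite{J} if $n=2$, and by Benci and Coron \cite{BeC} if $n\geq3$. For the Plateau problem a first solution is due to Morrey \cite{Mo1}, and Ji and Wang \cite{JW} obtained a second one for curves in $S^n$. If $n=2$ there are infinitely many homotopy classes, and those which contain a minimiser were determined in \cite{So,Qi,K}. If $n\geq3$ there is only one homotopy class, and we are not aware of a general result that gives more than two solutions of either problem. Special curves with infinitely many minimal surfaces have been constructed, see for example \cite{BKe,Fam}, while a generic curve in $\R^3$ spans only finitely many minimal discs \cite{BT}.

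Here we prove the analogue of the theorem of Morse and Serre for discs in spheres of even dimension. We make no attempt to exclude bubbling. Instead we define min-max values $c_k$ and show that
\begin{itemize}
\item $c_k$ agrees modulo $4\pi$ with the energy of a solution;
\item the sequence $c_k-4\pi k$ is bounded from below;
\item this sequence is non-increasing, and it does not become constant unless there is a solution of a very special type.
\end{itemize}

The second statement is a lower bound on the area of families of spheres in which the constant has to be sharp. We obtain it from the holonomy of $TS^n$ and the Birkhoff stratification of the loop group of $SO(n)$, in the spirit of Atiyah and Bott \cite{AB}.

The third statement builds on the observation of \cite{BC,J,BeC} that a sphere can be attached to a solution for less than $4\pi$. The use of such a gain for whole min-max families goes back to Taubes \cite{T}. We need the gain on a cycle of spheres of dimension $2n-4$, twice the dimension used in \cite{BeC}. On this cycle the usual first order gain vanishes somewhere if the solution is conformal. For minimal surfaces we therefore glue along a slit and use the second fundamental form, which recalls the connected sums of Bauer and Kuwert \cite{BK}.

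In section \ref{sect:def} we set up the min-max problem and state the results. The three statements above are proved in sections \ref{sect:flow}, \ref{sect:lower} and \ref{sect:attach}, and combined in section \ref{sect:proof}. Two auxiliary lemmas are proved in the appendix.

\section{Definition of the min-max problem}\label{sect:def}

\subsection{The two boundary value problems}

Throughout, $n=2m\geq4$, $S^n\subset\R^{n+1}$ is the unit sphere and $D\subset\C$ is the open unit disc. Let $\W$ be the set of maps $u:\bar D\to S^n$ of class $C^0\cap H^1$, with the topology of $C^0(\bar D)\cap H^1(D)$. We write
$$E(u)=\frac12\int_D|\na u|^2,\qquad A(u)=\int_D|\partial_1u\wedge\partial_2u|,\qquad \Phi(u)=u_z\cdot u_z,$$
where the dot denotes the complex bilinear product. Integrals over a subset $U$ are denoted by $E(u,U)$ and $A(u,U)$. The squares of the energy density and of the area density differ by $4|\Phi|^2$, so
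\begin{equation}\label{eq:EA}
0\leq E-A\leq 2\norm{\Phi}_{L^1}\leq\sqrt{2E\,(E-A)}.
\end{equation}

We fix a Lipschitz map $\gamma:\partial D\to S^n$ and treat two problems in parallel.
\begin{itemize}
\item[(D)] A \emph{solution} of the Dirichlet problem is a harmonic map $w\in\W$ with $w|_{\partial D}=\gamma$. The function $\Phi(w)$ is then holomorphic, and we call $w$ \emph{exceptional} if $\Phi(w)\equiv0$. We set $\F=E$.
\item[(P)] For the Plateau problem $\gamma$ is injective, with image $\Gamma$. A \emph{solution}, or \emph{minimal disc spanning $\Gamma$}, is a harmonic map $w\in\W$ with $\Phi(w)\equiv0$ whose trace is a weakly monotone parametrisation of $\Gamma$. Since $w_{z\bar z}=-|w_z|^2w$, the function
$$\Psi(w):=w_{zz}\cdot w_{zz}$$
is then holomorphic. We call $w$ \emph{exceptional}, or \emph{isotropic}, if $\Psi(w)\equiv0$. We set $\F=A$.
\end{itemize}
Geometrically, a minimal disc is isotropic if its ellipse of curvature is everywhere a circle. In $S^4$ these are the superminimal discs.

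\subsection{Admissible families}

A \emph{family} is a continuous map $x\mapsto u_x$ from a finite connected polyhedron $X$ to $\W$ such that $u_x(\partial D)\subset\gamma(\partial D)$. Fix a point $q_*\notin\gamma(\partial D)$. Pulling back the orientation class in $H^n(S^n,S^n\setminus\{q_*\};\Q)$ by $(x,z)\mapsto u_x(z)$ gives a class
$$a\in H^n(X\times\bar D,X\times\partial D;\Q)\cong H^{n-2}(X;\Q).$$
It is invariant under homotopies of families, and under composition with orientation preserving diffeomorphisms of $\bar D$ that depend continuously on $x$.

\begin{defn}
For $k\in\N_0$, a \emph{$k$-family} is a family with $a^{2k}\neq0$ and $u_x|_{\partial D}=\gamma$ for all $x$. We set
$$c_k:=\inf\big\{\max_{x\in X}\F(u_x):\ (u_x)\text{ is a $k$-family}\big\}.$$
\end{defn}

Any Lipschitz extension $u_*$ of $\gamma$ is a $0$-family, so $c_0<\infty$. We shall see in Proposition \ref{prop:strict} that all $c_k$ are finite.

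\subsection{Main results}

\begin{thm}[Plateau problem]\label{thm1}
Let $n\geq4$ be even and let $\Gamma\subset S^n$ be a rectifiable Jordan curve that spans no isotropic minimal disc. Then $\Gamma$ spans infinitely many minimal discs whose areas are pairwise different, even modulo $4\pi$.
\end{thm}

\begin{thm}[Dirichlet problem]\label{thm2}
Let $n\geq4$ be even and let $\gamma:\partial D\to S^n$ be a Lipschitz map that has no weakly conformal harmonic extension in $\W$. Then $\gamma$ has infinitely many harmonic extensions whose energies are pairwise different, even modulo $4\pi$.
\end{thm}

\begin{cor}\label{cor}
Let $n\geq4$ be even.
\begin{itemize}
\item[(i)] Every rectifiable Jordan curve in $S^n$ that contains a geodesic segment, in particular every polygon, spans infinitely many minimal discs of pairwise different area.
\item[(ii)] The same holds for a residual set of smooth embeddings $\partial D\to S^n$ in the $C^\infty$ topology.
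\item[(iii)] For a residual set of $\gamma\in C^\infty(\partial D,S^n)$ the Dirichlet problem has infinitely many solutions of pairwise different energy.
\end{itemize}
\end{cor}

\begin{rmk}
Constant data show that the hypothesis of Theorem \ref{thm2} cannot simply be dropped. We do not prove that the areas or energies are unbounded. Odd dimensions also remain open: there $a$ has odd degree, so $a^2=0$.
\end{rmk}

\section{Tightening of families}\label{sect:flow}

In this section we prove

\begin{prop}\label{prop:tight}
Suppose that $c_k<\infty$ and let $d=2k(n-2)$. There are families $(u^i_x)_{x\in X_i}$, $i\in\N$, with $\dim X_i\leq d$, that have the following properties.
\begin{itemize}
\item[(i)] The maps $u^i_x\circ(\psi^i_x)^{-1}$ form a $k$-family. Here $\psi^i_x$ are orientation preserving diffeomorphisms of $\bar D$ which depend continuously on $x$ and fix the third roots of unity, and $\psi^i_x=\mathrm{id}$ in case (D).
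\item[(ii)] $\max_xE(u^i_x)\to c_k$.
\item[(iii)] If $E(u^i_{x_i})\to c_k$ along a subsequence, then a further subsequence converges weakly in $H^1$ to a solution $w$ with $c_k-E(w)\in4\pi\N_0$.
\end{itemize}
\end{prop}

\subsection{A gradient flow without finite time singularities}

We need a flow that depends continuously on its initial data, so we let the map move by rotations of the target. For $u\in W^{1,4}(D,S^n)$ consider the $\mathfrak{so}(n+1)$-valued vector field
$$\Omega(u)=\na u\,u^T-u\,\na u^T .$$
We recall that $\Omega(u)u=\na u$, and that $u$ is weakly harmonic if and only if $\dv\Omega(u)=0$. Let $\xi(u)\in W^{1,4}_0(D,\mathfrak{so}(n+1))$ solve $\Delta\xi=\dv\Omega(u)$, so that $\norm{\na\xi}_{L^4}\leq C\norm{\na u}_{L^4}$.

\begin{lemma}\label{lemma:flow}
The equation $\partial_tu=-\xi(u)u$ defines a continuous flow on $W^{1,4}(D,S^n)$ for all $t\geq0$. It preserves the boundary values and satisfies
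\begin{equation}\label{eq:flow}
\tfrac d{dt}E(u)=-\tfrac12\norm{\na\xi}_{L^2}^2,\qquad
\norm{\partial_tu}_{L^2}+\norm{\partial_t\Phi(u)}_{L^1}\leq C(1+E(u))\norm{\na\xi}_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
The right-hand side is a bounded cubic map of the Banach space $W^{1,4}(D,\R^{n+1})$, so we are dealing with an ordinary differential equation. It preserves $|u|=1$ and $u|_{\partial D}$, because $\xi$ is skew and vanishes on $\partial D$. From $\partial_t\na u=-(\na\xi)u-\xi\na u$ and the skew symmetry we get
$$\tfrac12\partial_t|\na u|^2=-\langle\na u,(\na\xi)u\rangle=-\tfrac12\langle\Omega(u),\na\xi\rangle,\qquad \partial_t\Phi=-2u_z\cdot(\xi_zu).$$
This gives \eqref{eq:flow}. It also gives $\frac d{dt}\norm{\na u}^4_{L^4}\leq C\norm{\na u}^4_{L^4}$, so solutions are global.
\end{proof}

\subsection{An energy identity}

The next lemma is a variant of the global compactness theorem of Brezis and Coron \cite{BC2}. We include a proof because of the Plateau boundary condition.

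\begin{lemma}\label{lemma:PS}
Let $u_i\in W^{1,4}(D,S^n)$ satisfy $E(u_i)\to c$ and $\norm{\na\xi(u_i)}_{L^2}\to0$, and suppose that $u_i|_{\partial D}=\gamma\circ\psi_i$ with $\psi_i$ as in Proposition \ref{prop:tight}. In case (P) suppose also that $\norm{\Phi(u_i)}_{L^1}\to0$. Then a subsequence converges weakly in $H^1$ to a solution $w$, and $c-E(w)\in4\pi\N_0$.
\end{lemma}

\begin{proof}
We pass to subsequences freely. By the Courant-Lebesgue lemma and the three-point-condition, $\psi_i|_{\partial D}$ converges uniformly to a weakly monotone map $\psi$. Hence the harmonic extensions $h_i:\bar D\to\R^{n+1}$ of $\gamma\circ\psi_i$ converge uniformly to the harmonic extension $h$ of $\gamma\circ\psi$.

Let $w$ be the weak limit of $u_i$. As $\Omega$ is weakly continuous, $\dv\Omega(w)=0$. Thus $\Omega(w)=\na^\perp B$ for some $B\in H^1$, and $\Delta(w-h)=\na^\perp B\cdot\na w$. By Wente's theorem \cite{W}, $w$ is continuous on $\bar D$, and so it is a smooth harmonic map in $D$.

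In the same way $\na u_i=(\na\xi(u_i))u_i+(\na^\perp B_i)u_i$ with $\norm{\na B_i}_{L^2}$ bounded. The Jacobians $\na^\perp B_i\cdot\na u_i$ are bounded in the Hardy space \cite{CLMS}. Extending functions in $H^1_0(D)$ by zero, we obtain
\begin{equation}\label{eq:BMO}
\Big|\int_D\na u_i\cdot\na r\Big|\leq C\norm{r}_{BMO(\R^2)}+o(1)\norm{\na r}_{L^2}\quad\text{for }r\in H^1_0(D,\R^{n+1}).
\end{equation}

\emph{Step 1: Extraction of bubbles.} Let $r_i^0=(u_i-h_i)-(w-h)$, which tends to zero weakly in $H_0^1(D)$. Consider discs $B_{\lambda_i}(p_i)$ that meet $D$, with $\lambda_i\to0$, and rescale them to unit size. The rescaled maps $h_i$, $h$ and $w$ tend to constants. So, up to a constant, the weak limit of the rescaled $r^0_i$ is a harmonic map into $S^n$ of finite energy, defined on $\R^2$ or on a half-plane. In the second case it has constant boundary values and is constant by \cite{L}. In the first case $\dist(p_i,\partial D)/\lambda_i\to\infty$ and the limit extends to a harmonic sphere \cite{SU}. It is therefore weakly conformal, and its energy lies in $4\pi\N_0$ by \cite{Ba}.

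If this limit $\omega$ is not constant we call it a bubble. With a logarithmic cut-off we then choose $\omega_i\in H^1_0(D)$ whose gradient differs from that of $\omega((\cdot-p_i)/\lambda_i)$ by $o(1)$ in $L^2(\R^2)$. We call two sequences of discs independent if
$$\frac{\lambda_i}{\lambda_i'}+\frac{\lambda_i'}{\lambda_i}+\frac{|p_i-p_i'|}{\lambda_i+\lambda_i'}\to\infty.$$
The associated bubbles then satisfy $\int|\na\omega_i||\na\omega_i'|\to0$.

Suppose that we have found bubbles $\omega^1,\dots,\omega^l$ on independent sequences of discs, and put $r^l_i=r^0_i-\sum_j\omega^j_i$. If $\norm{r_i^l}_{BMO}\not\to0$, there are discs on which the mean oscillation of $r^l_i$ stays away from zero. Their radii tend to zero, since $r^l_i\to0$ in $L^1$. By Rellich's theorem the rescaled $r_i^l$ have a non-constant weak limit. On the earlier discs the rescaled $\na r^l_i$ tend weakly to zero, so the new discs are independent of them. The limit is thus a new bubble $\omega^{l+1}$, and
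$$E(r^{l+1}_i)=E(r^l_i)-E(\omega^{l+1})+o(1).$$

After finitely many steps we therefore have $\norm{r^l_i}_{BMO}\to0$. With respect to the Dirichlet product, $r^l_i$ is asymptotically orthogonal to $h_i$, to $w-h$, to each $\omega^j_i$ and, by \eqref{eq:BMO}, to $u_i$. Hence $r^l_i\to0$ in $H^1$. With $k_i=h_i-h$ this reads
\begin{equation}\label{eq:decomp}
\na u_i=\na w+\na k_i+\sum_j\na\omega^j_i+o(1)\quad\text{in }L^2(D).
\end{equation}

\emph{Step 2: The boundary term.} We have $|\na k_i|\leq C\norm{k_i}_{L^\infty}/\dist(\cdot,\partial D)$ and $\norm{k_i}_{L^\infty}\to0$. So the product of any two different terms on the right of \eqref{eq:decomp} tends to zero in $L^1$, and
$$E(u_i)=E(w)+E(k_i)+\sum_jE(\omega^j)+o(1),\qquad \norm{\Phi(u_i)-\Phi(w)-\Phi(k_i)}_{L^1}\to0.$$
In case (D) we have $k_i=0$ and are done. In case (P) we use that $\Phi(u_i)\to0$ in $L^1$, while $\Phi(k_i)\to0$ locally uniformly in $D$. It follows that $\Phi(w)=0$, and then that $\norm{\Phi(k_i)}_{L^1}\to0$. Since $A(k_i)\to0$ by Lemma \ref{lemma:MT}, estimate \eqref{eq:EA} gives $E(k_i)\to0$.
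\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tight}]
Take a $k$-family with $\max\F<c_k+1/i$. Restriction to the $d$-skeleton is injective on $H^d$, so we may assume that $\dim X_i\leq d$. By Lemma \ref{lemma:reparam} we can approximate and reparametrise this family to obtain one that is continuous in $W^{1,4}$ and satisfies (i), as well as $E\leq\F+1/i\leq c_k+2/i$ for all $x$.

Let $u^i_x(t)$ be its evolution under the flow of Lemma \ref{lemma:flow}, and let $u^i_x=u^i_x(1)$. Property (i) is preserved. It implies $\max_xE(u^i_x)\geq c_k$, and so (ii) holds.

If $E(u^i_{x_i})\to c_k$, then $\int_0^1\norm{\na\xi(u^i_{x_i}(t))}_{L^2}^2dt\to0$. Choose times $t_i\in[0,1]$ at which the integrand tends to zero. By \eqref{eq:flow} we have $u^i_{x_i}(t_i)-u^i_{x_i}\to0$ in $L^2$. In case (P), \eqref{eq:EA} and \eqref{eq:flow} also give $\Phi(u^i_{x_i}(t_i))\to0$ in $L^1$. Now (iii) follows from Lemma \ref{lemma:PS}.
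\end{proof}

\section{A sharp lower bound}\label{sect:lower}

\begin{prop}\label{prop:lower}
If $u_*$ is a Lipschitz extension of $\gamma$, then $c_k\geq4\pi k-A(u_*)$ for all $k$.
\end{prop}

\subsection{The loop group}

Let $\Omega G$ be the group of smooth based loops in $G=SO(2m)$. For $\lambda\in\Z^m$ let $g_\lambda$ be the loop that rotates the $j$-th coordinate plane $\lambda_j$ times, and put $|\lambda|=\sum|\lambda_j|$. The conjugates of $g_{(1,0,\dots,0)}$ form a copy $\G\subset\Omega G$ of the Grassmannian of oriented planes in $\R^n$. This is Bott's generating variety \cite{Bo}. We use the following standard facts, for which we refer to \cite[\S\S8.4--8.6]{PS} and, for (L3), to \cite[\S4]{MV}.

\begin{itemize}
\item[(L1)] $\Omega G$ is the disjoint union of the Birkhoff strata $\Sigma_\lambda$, $\lambda\in\Z^m$. Each $g\in\Sigma_\lambda$ is a product $g_-g_\lambda g_+$, where $g_+$ and $g_-$ extend to holomorphic maps into $SO(n,\C)$ on $D$ and on $\hat\C\setminus\bar D$ respectively.
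\item[(L2)] Let $\Lambda_N=\{\lambda:|\lambda|\leq N,\ |\lambda|\equiv N\bmod2\}$. The set $\U_N=\bigcup_{\Lambda_N}\Sigma_\lambda$ is open. It contains the Schubert variety $S_N=\bigcup_{\Lambda_N}C_\lambda$, where $C_\lambda$ are the Bruhat cells, and its homology is spanned by the classes of the subvarieties $\bar C_\lambda$, $\lambda\in\Lambda_N$. (Each $\Sigma_\lambda$ is contractible and is met by $\bar C_\lambda$ transversally in a single point. One adds the strata one at a time and applies the Thom isomorphism.)
\item[(L3)] The manifold $\G^N$ has the structure of a projective variety, the convolution variety, for which the pointwise product $\mu_N:\G^N\to\Omega G$ is a morphism onto $S_N$.
\end{itemize}

By (L3), each $\bar C_\lambda\subset S_N$ is the image of a subvariety of $\G^N$ of the same dimension. Therefore
\begin{equation}\label{eq:onto}
(\mu_N)_*:H_*(\G^N;\Q)\to H_*(\U_N;\Q)\quad\text{is surjective.}
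\end{equation}

For $\eta\in\mathfrak{so}(n)$ let $\norm\eta$ be half the sum of the absolute values of its eigenvalues. This is a conjugation invariant norm, and it bounds the operator norm of $\eta$ on every $\Lambda^l\C^n$. We define the length of a loop by $\ell(g)=\int_0^{2\pi}\norm{g^{-1}g'}\,dt$.

\begin{lemma}\label{lemma:length}
If $g\in\Sigma_\lambda$, then $\ell(g)\geq2\pi|\lambda|$.
\end{lemma}

\begin{proof}
Let $v\in\Lambda^l\C^n$ be the wedge product of the eigenvectors of $g_\lambda$ with negative exponent, so that $g_\lambda(z)v=z^{-|\lambda|}v$. The maps $s_+=g_+^{-1}v$ and $s_-=g_-v$ are holomorphic and nowhere zero, and $gs_+=z^{-|\lambda|}s_-$ on $\partial D$. Let
$$I(s)=\int_0^{2\pi}\frac{\im\langle\partial_ts,s\rangle}{|s|^2}\,dt,$$
with the Hermitian product. For holomorphic $s$ the integrand is $\partial_r\log|s|$, and $\log|s|$ is subharmonic. So $I(s_+)\geq0\geq I(s_-)$. Since $g$ acts unitarily,
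$$-\ell(g)\leq I(s_+)-\ell(g)\leq I(gs_+)=-2\pi|\lambda|+I(s_-)\leq-2\pi|\lambda|.\qedhere$$
\end{proof}

\subsection{Characteristic classes}

Regarding loops as clutching functions gives an oriented vector bundle $V$ over $\Omega G\times S^2$. For a characteristic class $c$ we put $\tau(c)=c(V)/[S^2]\in H^*(\Omega G)$. The pointwise product is homotopic to concatenation, so $\mu_N^*\tau(c)$ is the sum of the pull-backs of $\tau(c)|_\G$ from the $N$ factors. We use the Euler class $\mathrm{eu}$ and the classes $P_j=\sum_ix_i^{2j}$, where $\pm x_i$ are the Chern roots.

\begin{lemma}\label{lemma:class}
Let $g:X\to\bigcup_{|\lambda|\leq N}\Sigma_\lambda$ be continuous, with $g^*\tau(P_j)=0$ for all $j\geq1$. Then $(g^*\tau(\mathrm{eu}))^{N+1}=0$ in $H^*(X;\Q)$.
\end{lemma}

\begin{proof}
Let $h$ and $f$ be the Euler classes of the tautological plane bundle $\Pi$ over $\G$ and of $\Pi^\perp$. As $\Pi\oplus\Pi^\perp$ is trivial,
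$$hf=0,\qquad f^2=(-h^2)^{m-1},\qquad\text{and so}\qquad f^3=0=h^{2m-1}.$$
Over $\G\times S^2$ we have $V=(\Pi\otimes_\C\mathcal O(1))\oplus\Pi^\perp$, for a suitable orientation of $S^2$. Hence $\tau(P_j)|_\G=2j\,h^{2j-1}$ and $\tau(\mathrm{eu})|_\G=f$.

Choosing one root from each pair of opposite roots of $1+(-t^2)^{m-1}$, we obtain a complex polynomial $p$ of degree $m-1$ with
$$p(0)=1,\qquad p(t)p(-t)=1+(-t^2)^{m-1}.$$
Let $\sum_jb_jt^{2j-1}=\log p(t)-\frac12\log(p(t)p(-t))$ be the odd part of the power series $\log p$. For $s\in\R$ put
$$\vartheta_s=s^{m-1}\tau(\mathrm{eu})+\sum_{j=1}^{m-1}\frac{b_js^{2j-1}}{2j}\,\tau(P_j)\in H^*(\Omega G;\C).$$
On $\G$ the above relations give
$$\exp\vartheta_s=p(sh)\exp\big(s^{m-1}f-\tfrac12s^{2m-2}f^2\big)=p(sh)(1+s^{m-1}f)=p(sh)+s^{m-1}f.$$
This has degree at most $m-1$ in $s$. So $\exp\mu_N^*\vartheta_s$ has degree at most $N(m-1)$, and by \eqref{eq:onto} the same holds for $\exp\vartheta_s$ on $\U_N$. The map $g$ takes values in the disjoint union of the open sets $\U_N$ and $\U_{N-1}$. Thus
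$$\exp g^*\vartheta_s=\exp\big(s^{m-1}g^*\tau(\mathrm{eu})\big)$$
has degree at most $N(m-1)$ as well, which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $(u_x)$ be a $k$-family and let $\eps>0$. Define maps $S^2\to S^n$ by using $u_x$ on the southern and $u_*$ on the northern hemisphere. Mollifying and projecting to $S^n$, we obtain smooth maps $U_x$ that depend continuously on $x$, all have the same value at the north pole, and satisfy
$$A(U_x)\leq M:=\max\F(u_x)+A(u_*)+\eps.$$
For the resulting map $U:X\times S^2\to S^n$ we have $U^*[S^n]/[S^2]=\pm a$, where $[S^n]$ is the orientation class.

Let $T_x(t)$ be parallel transport in $U_x^*TS^n$ from the north to the south pole along the meridian of longitude $t$. Then $g_x(t)=T_x(0)^{-1}T_x(t)$ defines a map $g:X\to\Omega G$, which is a clutching function for $U^*TS^n$. Moreover $g_x^{-1}g_x'(t)$ is the integral along the meridian of conjugates of the curvature. The curvature of $S^n$ satisfies $\norm{R(v,v')}=|v\wedge v'|$, so $\ell(g_x)\leq A(U_x)\leq M$. By Lemma \ref{lemma:length}, $g$ takes values in the strata with $|\lambda|\leq N:=\lfloor M/2\pi\rfloor$.

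The bundle $TS^n$ is stably trivial and has Euler class $2[S^n]$. So $g^*\tau(P_j)=0$ and $g^*\tau(\mathrm{eu})=\pm2a$. Lemma \ref{lemma:class} gives $a^{N+1}=0$. Hence $2k\leq N$, that is $M\geq4\pi k$.
\end{proof}

\section{Attaching spheres}\label{sect:attach}

\begin{prop}\label{prop:strict}
For every $k$ we have $c_{k+1}\leq c_k+4\pi$. If there is no exceptional solution, then $c_{k+N}<c_k+4\pi N$ for $N=2k(n-2)+1$.
\end{prop}

\subsection{The standard modification}

Our spheres are parametrised by the closed manifold
$$Y=\{y=(e,\nu)\in\R^n\times\R^{n+1}:\ e_1,e,\nu\text{ are orthonormal}\},$$
an $S^{n-2}$-bundle over $S^{n-2}$. Let $P_e(z)=(\re z)e_1+(\im z)e$, and let $\mathrm{st}$ be stereographic projection of the unit sphere from $e_{n+1}$ to $\R^n\cup\{\infty\}$. For $1\leq|z|\leq\infty$ put
$$H_y(z)=\mathrm{st}\Big(\frac{2P_e(z)+(|z|^2-1)\nu}{|z|^2+1}\Big).$$
This is a conformal parametrisation of a spherical cap, and $H_y=P_e$ on $|z|=1$.

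Given $u\in\W$, we call $\mathbf p=(p,\theta,L,s,R)$ a set of \emph{data} if $p\in D$, $\theta\in\C$ has modulus one, $L:\R^n\to T_{u(p)}S^n$ is an oriented isometry, $s>0$ and $R\geq4$. We identify $\R^n\cup\{\infty\}$ with $S^n$ by the conformal map
$$v\mapsto\frac{(1-|v|^2/4)u(p)+Lv}{1+|v|^2/4}.$$
In this chart the metric is $(1+|v|^2/4)^{-2}|dv|^2$, and $z\mapsto u(p+\theta z)$ is represented by a map $f$ with $f(0)=0$.

Fix a smooth function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For small $\rho>0$ we define $S_y(u,\mathbf p,\rho)\in\W$ to be $u$ outside $B_{\rho R}(p)$, and to take at $p+\theta\rho\zeta$ the value
\begin{equation}\label{eq:standard}
\begin{cases}
\chi(R|\zeta|)\,f(\rho\zeta)+\chi(R/|\zeta|)\,\rho s\,P_e(1/\zeta)&\text{if }1/R\leq|\zeta|\leq R,\\
\rho sR\,H_y(1/(R\zeta))&\text{if }|\zeta|\leq1/R.
\end{cases}
\end{equation}
This depends continuously on all parameters. We call the two pieces the \emph{neck} and the \emph{cap}. Among the spherical caps in $S^n$ with a given boundary circle, the one of largest area lies in a great sphere. Thus for $\rho sR<2$
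\begin{equation}\label{eq:cap}
A(\text{cap})=E(\text{cap})\leq4\pi-E\big(\rho sP_e,\{|z|\leq R\}\big),
\end{equation}
where all terms are computed in the spherical metric.

Let $U\Subset D$ be an open disc. A \emph{modification of $u$ in $U$} is a continuous map $v:Y\to\W$ with $v_y=u$ outside $U$. We set
$$\cost(v)=\max_{y\in Y}\F(v_y,U)-E(u,U)-4\pi.$$
The energy of the neck is at most $C\big(E(u,B_{\rho R}(p))+\sup_{|z|\leq\rho R}|f|^2+\rho^2\big)$. So for $p\in U$
\begin{equation}\label{eq:cheap}
\limsup_{\rho\to0}\ \cost S(u,\mathbf p,\rho)\leq0,\quad\text{uniformly on compact sets of pairs }(u,\mathbf p).
\end{equation}

Now let $(u_x)$ be a family with $u_x(1)$ independent of $x$, and let $U_1,\dots,U_N\Subset D$ be disjoint discs with centres $p_j$. The maps $x\mapsto u_x(p_j)$ are null-homotopic, so we can choose data at $p_j$ that depend continuously on $x$. Applying \eqref{eq:standard} in each $U_j$, with parameter $y_j$, we obtain a family over $X\times Y^N$.

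\begin{lemma}\label{lemma:top}
If $a^{2k}\neq0$, then the class $\hat a$ of this new family satisfies $\hat a^{2(k+N)}\neq0$.
\end{lemma}

\begin{proof}
As $Y$ has no cohomology in degrees $1,\dots,n-3$, the class $\hat a$ is the sum of its restrictions to the factors. If $\nu=-e_{n+1}$, then \eqref{eq:standard} takes values in $\R^n$ and is homotopic to $f(\rho\zeta)$ by linear interpolation. So $\hat a$ restricts to $a$ on $X$.

Let $a_Y$ be the restriction to a factor $Y$, which is the class of $y\mapsto S_y(u,\mathbf p,\rho)$ for some fixed $u$. Since $\pi_2(S^n)=0$, we may deform $u$ relative to $\partial D$ until it omits $q_*$ and satisfies $u(p)=-q_*$. Then $q_*$ is the point $\infty$ of the chart. It is attained exactly when $\zeta=0$ and $\nu=e_{n+1}$, and it is attained transversally. So $\pm a_Y$ is Poincar\'e dual to the section $\{\nu=e_{n+1}\}\cong S^{n-2}$ of $Y$. The normal bundle of this section is $TS^{n-2}$. As $n$ is even, $\langle a_Y^2,[Y]\rangle=\pm2$.

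One K\"unneth component of $\hat a^{2(k+N)}$ is therefore a positive multiple of the non-zero class $a^{2k}\times a_Y^2\times\dots\times a_Y^2$.
\end{proof}

\subsection{Modifications of negative cost}

\begin{lemma}\label{lemma:gain}
Let $w$ be a solution and let $B\Subset U$ be a disc with centre $p$. Assume that $\Phi(w)(p)\neq0$ in case (D), and that $\Psi(w)(p)\neq0$ and $\na w(p)\neq0$ in case (P). Then there are $\rho_0,c,C>0$ with the following property.

If $u\in\W$ is harmonic on $B$ and sufficiently close to $w$ in $C^3(B)$, then there are data $\mathbf p$ at $p$ and modifications $v^\rho$ of $u$ in $U$, depending continuously on $\rho\in(0,\rho_0]$, such that
$$\cost(v^\rho)\leq-c\rho^4.$$
Moreover $v^\rho$ can be joined to $S(u,\mathbf p,\rho)$ through modifications of cost at most $C\rho^2$.
\end{lemma}

\begin{proof}
Choose $\theta$ with $\re(\theta^2\Phi(w)(p))>0$ in case (D), and with $\re(\theta^4\Psi(w)(p))<0$ in case (P). Then choose $L$ and $s$ so that $\partial_1f(0)=se_1$. The number $R$ will be fixed below. We write
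$$P=sP_e,\qquad f_\rho(z)=\rho^{-1}f(\rho z),$$
both considered on $|z|\leq R$. We denote by $E_\rho$ the energy with respect to the target metric $(1+\rho^2|v|^2/4)^{-2}|dv|^2$, so that $E_0$ is the Euclidean energy. All estimates below are uniform in $y$ and $u$.

\emph{Case (D).} We take $v^\rho=S(u,\mathbf p,\rho)$. Let $F=df(0)$ and $\check P(\zeta)=P(1/\zeta)$, and let $\chi_1,\chi_2$ be the two cut-off functions in \eqref{eq:standard}. By \eqref{eq:cap},
$$\rho^{-2}\cost(v^\rho)\leq\max_e\big[E_0(\chi_1F+\chi_2\check P)-E_0(F)-E_0(P)\big]+C_R\rho,$$
where the first energy is taken over the neck. The terms $E_0(\chi_1F)$ and $E_0(\chi_2\check P)$ equal $E_0(F)$ and $E_0(P)$ up to $O(R^{-2})$. For the mixed term, note that $\chi_1F$ is harmonic on $|\zeta|>1$ and that $\chi_2\check P$ is harmonic on $|\zeta|<1$. Integrating by parts on both regions gives
$$\int\na(\chi_1F)\cdot\na(\chi_2\check P)=-2\int_{|\zeta|=1}F\cdot\check P=-2\pi s\big(s-\partial_2f(0)\cdot e\big).$$
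By the choice of $\theta$ we have $|\partial_2f(0)|<s$, so this is negative for every $e$. It remains to take $R$ large and then $\rho_0$ small.

\emph{Case (P).} We keep the cap and replace the neck. The map $f$ is harmonic and the Christoffel symbols of our chart vanish at $0$, so $\Delta f(0)=0$. Hence
\begin{equation}\label{eq:taylor}
f_\rho(z)=P(z)+b\im z+\rho\big(\alpha\re z^2+\beta\im z^2\big)+T(z),\qquad\norm T_{C^1}\leq C_R\rho^2,
\end{equation}
where $b=\partial_2f(0)-se$ and $f_{zz}(0)=\alpha-i\beta$. For $u=w$ we have $|\alpha|^2-|\beta|^2=\re(\theta^4\Psi(w)(p))$. So there is $c_0>0$ such that $|\beta|^2-|\alpha|^2\geq c_0$ for all $u$ under consideration.

Let $z=\zeta+1/\zeta$ and consider the annulus $\An=\{\zeta:|z|\leq R\}$. Each of its halves $\An^\pm=\An\cap\{|\zeta|^{\pm1}>1\}$ is mapped by $z$ conformally onto the slit disc $\{|z|\leq R\}\setminus[-2,2]$. Let $0\leq\eta(z)\leq1$ be a cut-off function which is $1$ on $|z|\leq3$, vanishes near $|z|=R$ and satisfies $\int|\na\eta|^2\leq C/\log R$. With $t=\arg\zeta$ and $r=\min(|\zeta|,|\zeta|^{-1})$ we put
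$$K^\pm=b\,r\sin t+\rho\beta\,r^2\sin2t\mp\rho\alpha\,(1+r^2\cos2t)\quad\text{on }\An^\pm,$$
and we define $Z:\An\to\R^n$ by
$$Z=f_\rho(z)-\eta T(z)+\eta K^+\ \text{ on }\An^+,\qquad Z=P(z)+\eta K^-\ \text{ on }\An^-.$$
On $|\zeta|=1$ we have $z=2\cos t$, so $f_\rho-T-P=2\rho\alpha(1+\cos2t)$ there. Thus $Z$ is continuous, and hence Lipschitz.

Fix a diffeomorphism $\kappa$ from $\{1/R\leq|\zeta|\leq R\}$ to $\An$ that maps the outer circle to the outer boundary, with $z\circ\kappa(\zeta)=\zeta$ on the outer circle and $z\circ\kappa(\zeta)=1/\zeta$ on the inner one. Then $\rho Z\circ\kappa$ has the same boundary values as the neck in \eqref{eq:standard}, and we let it be the neck of $v^\rho$. Both necks have gradient $O(\rho)$ in $\zeta$. So linear interpolation joins $v^\rho$ to $S(u,\mathbf p,\rho)$ at a cost of at most $C\rho^2$.

Area does not depend on the parametrisation and is bounded by energy. So \eqref{eq:cap} gives
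\begin{equation}\label{eq:costP}
\rho^{-2}\cost(v^\rho)\leq\max_e\big[E_\rho(Z)-E_\rho(f_\rho)-E_\rho(P)\big].
\end{equation}
On $\An^+$ and $\An^-$ the map $Z$ differs from $f_\rho(z)$ and $P(z)$ by at most $C_R(|b|+\rho)$ in $C^1$. Replacing $E_\rho$ by $E_0$ in \eqref{eq:costP} therefore causes an error of at most $C_R\rho^2(|b|+\rho)$. The terms involving $T$ contribute an error of the same size, since $f_\rho-T$ is a harmonic polynomial and hence orthogonal to $\eta T$ for the Dirichlet product. We may thus compute with $E_0$ and with $T=0$.

On $|\zeta|=1$ the radial derivatives of $f_\rho(z)$ and $P(z)$ are odd in $t$, and by \eqref{eq:taylor} their difference is $2b\sin t+4\rho\beta\sin2t$. Integrating by parts, we find that the terms linear in $K^\pm$ add up to
$$-\int_0^{2\pi}(2b\sin t+4\rho\beta\sin2t)\cdot(b\sin t+\rho\beta\sin2t)\,dt=-2\pi|b|^2-4\pi\rho^2|\beta|^2.$$
The functions $r^j\sin jt$ and $r^j\cos jt$ are mutually orthogonal and have Dirichlet integral $\pi j$ on either side of the unit circle. So the quadratic terms satisfy
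$$E_0(\eta K^+)+E_0(\eta K^-)\leq(1+\eps_R)\big(\pi|b|^2+2\pi\rho^2(|\alpha|^2+|\beta|^2)\big),$$
where $\eps_R\to0$ as $R\to\infty$. For a sufficiently large fixed $R$, the bracket in \eqref{eq:costP} is therefore at most
$$-\tfrac\pi2|b|^2-\pi c_0\rho^2+C_R\rho^2(|b|+\rho).$$
For small $\rho$ this is at most $-c_0\rho^2$, whatever the value of $b$.
\end{proof}

The members of a tight family are only weakly close to a solution. We next show that this is enough.

\begin{defn}
A map $u\in\W$ is \emph{$\delta$-good in $U$} if the following holds for all data $\mathbf p$ with $p\in U$ and all $\eps>0$. For all sufficiently small $\rho$, the modification $S(u,\mathbf p,\rho)$ can be joined, through modifications of $u$ in $U$ of cost at most $\eps$, to one of cost at most $-\delta$.
\end{defn}

We use harmonic replacement in the form given by Colding and Minicozzi \cite[\S3.1]{CM}. There is $\eps_1>0$ such that weakly harmonic maps from a disc to $S^n$ of energy at most $\eps_1$ minimise energy and are determined by their boundary values. Every map in $C^0\cap H^1$ of energy at most $\eps_1$ has such a harmonic replacement, which depends continuously on the map in $C^0\cap H^1$. We take $\eps_1$ so small that the interior estimates of \cite{SU} apply.

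\begin{lemma}\label{lemma:good}
Let $u_i\in\W$ converge weakly in $H^1$ to a solution $w$ that is not exceptional, and let $U\Subset D$ be an open disc. Then there is $\delta>0$ such that infinitely many $u_i$ are $\delta$-good in $U$.
\end{lemma}

\begin{proof}
Along a subsequence the energy measures of $u_i$ converge to a finite measure. The hypothesis of Lemma \ref{lemma:gain} fails only at isolated points, so it holds at some $p\in U$ which is not an atom of this measure. Choose $B_{2r}(p)\Subset U$ with $E(u_i,B_{2r}(p))\leq\eps_1$ for large $i$.

For $t\in[0,1]$ let $u_i^t$ be obtained from $u_i$ by harmonic replacement on $B_{2tr}(p)$. This is a continuous path in $\W$ starting at $u_i$, and $E(u_i^t,U)\leq E(u_i,U)$. So a modification of $u^t_i$ in $U$ is also a modification of $u_i$, of no greater cost. Any weak limit of $u_i^1$ is harmonic on $B_{2r}(p)$, with energy at most $\eps_1$ and with the boundary values of $w$. It therefore equals $w$, and $u^1_i\to w$ in $C^3(B_r(p))$. For large $i$ we can thus apply Lemma \ref{lemma:gain} to $u^1_i$, obtaining data $\mathbf p^1$ and modifications $v^\rho$.

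Fix such an $i$, data $\mathbf p^0$ for $u_i$ and $\eps>0$. The data with $p\in U$ form a bundle with connected fibres over the path $u^t_i$, so we can join $\mathbf p^0$ to $\mathbf p^1$ by data $\mathbf p^t$ for $u^t_i$. For small $\rho$, the modifications $S(u^t_i,\mathbf p^t,\rho)$ have cost at most $\eps$ by \eqref{eq:cheap}, and so do those on the path from $S(u^1_i,\mathbf p^1,\rho)$ to $v^\rho$. Finally we increase $\rho$ to $\rho_0$. This proves the claim with $\delta=c\rho_0^4$.
\end{proof}

\subsection{Modifying a whole family}

There is no reason why the paths just constructed should depend continuously on $u$, since the point $p$ has to avoid the bubbles. We get around this by attaching $\dim X+1$ spheres, each of which is responsible for a disjoint union of small subsets of $X$.

\begin{proof}[Proof of Proposition \ref{prop:strict}]
By induction we may assume that $c_k<\infty$. Let $(u^i_x)$ be the families of Proposition \ref{prop:tight}. Apply one standard modification and compose with $(\psi^i_x)^{-1}$, which does not change $\F$. By Lemma \ref{lemma:top} the result is a $(k+1)$-family, and \eqref{eq:cheap} gives $c_{k+1}\leq c_k+4\pi$.

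Now suppose that there is no exceptional solution. Let $d=2k(n-2)$ and $N=d+1$, and fix disjoint open discs $U_0,\dots,U_d\Subset D$. We claim that there is $\delta>0$ such that, for all large $i$,
\begin{equation}\label{eq:allgood}
E(u^i_x)\geq c_k-\delta\quad\Longrightarrow\quad u^i_x\text{ is $\delta$-good in each }U_j.
\end{equation}
Otherwise we find an index $j$ and members $u_l$ of the families with index $i_l\to\infty$, such that $E(u_l)\to c_k$ and $u_l$ is not $\delta_l$-good in $U_j$, where $\delta_l\to0$. By Proposition \ref{prop:tight} a subsequence converges weakly to a solution. This contradicts Lemma \ref{lemma:good}.

Fix a large $i$, which we omit from the notation, and fix $\eps>0$. Let $S^j_{x,y}$ be the standard modifications of $u_x$ in $U_j$ used in Lemma \ref{lemma:top}. We choose $\rho$ so small that their cost is at most $\eps$, for this and every smaller value of $\rho$. Let
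$$X'=\{x:E(u_x)\geq c_k-\delta\}.$$
For $x\in X'$ we first decrease $\rho$ and then use \eqref{eq:allgood}. This gives paths $v^{j,x}_{t,y}$, $t\in[0,1]$, of modifications of $u_x$ in $U_j$. They start at $S^j_{x,y}$, have cost at most $\eps$, and end with cost at most $-\delta$.

For $x'$ near $x$ let $v^{j,x}_{t,y}(x')$ be the radial projection to $S^n$ of
$$v^{j,x}_{t,y}+S^j_{x',y}-S^j_{x,y}.$$
This is a path of modifications of $u_{x'}$ in $U_j$ which starts at $S^j_{x',y}$. Since $[0,1]\times Y$ is compact, there is an open neighbourhood $O_x$ of $x$ on which it is well defined and has cost at most $\cost(v^{j,x}_t)+\eps$, for all $t$ and $j$.

Triangulate $X$ and pass to the barycentric subdivision. For a simplex $\sigma$ of the original triangulation, let $\lambda_\sigma$ be the barycentric coordinate function of the vertex at its centre, and let $V_\sigma=\{\lambda_\sigma>0\}$. The sets $V_\sigma$ with $\dim\sigma=j$ are pairwise disjoint, and $\sum\lambda_\sigma=1$. So at each point of $X$ at least one of the functions
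$$t_\sigma=\min(1,N\lambda_\sigma)$$
equals $1$. We take the triangulation so fine that each $V_\sigma$ which meets the compact set $X'$ lies in some $O_{x(\sigma)}$.

We define a family $\hat u$ over $X\times Y^N$ as follows. The map at $(x,y_0,\dots,y_d)$ equals $u_x$ outside the discs $U_j$. On $U_j$ it equals
$$v^{j,x(\sigma)}_{t_\sigma(x),y_j}(x)$$
if $x\in V_\sigma$ for a $j$-simplex $\sigma$ with $V_\sigma\cap X'\neq\emptyset$, and it equals $S^j_{x,y_j}$ otherwise. This family is continuous, because $t_\sigma$ vanishes on $\partial V_\sigma$. Scaling the $t_\sigma$ to zero deforms it into the family of Lemma \ref{lemma:top}. So after composition with $\psi_x^{-1}$ it is a $(k+N)$-family.

Each of the $N$ modifications costs at most $2\eps$. If $x\in X'$, then at least one of them costs at most $\eps-\delta$. If $x\notin X'$, then $E(u_x)<c_k-\delta$. In both cases
$$\F(\hat u)\leq\max_xE(u_x)-\delta+4\pi N+2N\eps.$$
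Letting $\eps\to0$ and then $i\to\infty$, we obtain $c_{k+N}\leq c_k+4\pi N-\delta$.
\end{proof}

\section{Proof of the main results}\label{sect:proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
For Theorem \ref{thm1} let $\gamma$ be a constant speed parametrisation of $\Gamma$. By Propositions \ref{prop:lower} and \ref{prop:strict}, the sequence $c_k-4\pi k$ is bounded from below, non-increasing and not eventually constant. So it takes infinitely many values in a bounded interval, and the $c_k$ represent infinitely many classes in $\R/4\pi\Z$. By Proposition \ref{prop:tight} each of these classes contains the energy of a solution. In case (P) this energy is the area.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We begin with a remark on an isotropic disc $w$ whose boundary curve $\Gamma$ contains a regular arc of class $C^{l,\alpha}$, $l\geq4$. By boundary regularity \cite[\S2.3]{DHT}, $w$ is of class $C^{l,\alpha}$ up to the corresponding arc of $\partial D$, and it is an immersion near a subarc $I$. Take conformal coordinates in which $\partial_1$ is tangent to $I$, and let $A_1$ and $A_2$ be the values of the second fundamental form on $(\partial_1,\partial_1)$ and $(\partial_1,\partial_2)$. Isotropy and the Codazzi equations say that
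\begin{equation}\label{eq:codazzi}
|A_1|=|A_2|,\quad A_1\cdot A_2=0,\quad\na^\perp_2A_1=\na_1^\perp A_2,\quad\na^\perp_1A_1=-\na^\perp_2A_2.
\end{equation}
If $A_1$ vanishes along a subarc of $I$, then so does $A_2$, and the span of $w,\partial_1w,\partial_2w$ is constant there. The component $v$ of $w$ orthogonal to this space solves $\Delta v+|\na w|^2v=0$ with zero Cauchy data, so it vanishes identically. In this case $\Gamma$ lies in a great $2$-sphere, and we call it \emph{planar}.

(i) Along a geodesic segment we have $A_1=0$. So either Theorem \ref{thm1} applies or $\Gamma$ is planar. In the second case $\Gamma$ bounds a Jordan domain $G\subset S^2$. Glue $j$ copies of $S^2$ crosswise to $G$ along disjoint slits. The resulting branched cover is conformally a disc, and by Carath\'eodory's theorem its uniformisation is a minimal disc spanning $\Gamma$. Its area is $|G|+4\pi j$.

(ii) For $M\in\N$ let $\mathcal E_M$ be the set of $C^1$ embeddings that span an isotropic disc of area at most $M$. This set is closed in the space of $C^1$ embeddings. Indeed, after imposing a three-point-condition, the traces of a corresponding sequence of discs subconverge uniformly. The discs subconverge smoothly away from finitely many points of $D$ by \cite{SU}, which preserves $\Phi=\Psi=0$, and the limit is continuous on $\bar D$ as in Lemma \ref{lemma:PS}. By Baire's theorem it now suffices to approximate a given smooth embedding in $C^l$, for any $l\geq4$, by curves that span no isotropic disc.

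We may assume that the given curve is not planar. On some arc its geodesic curvature vector is then $\kappa\mathbf n$, with $\kappa>0$ and $|\mathbf n|=1$. Complete the position vector, the unit tangent and $\mathbf n$ to a smooth orthonormal frame along this arc. In the differential equation for the frame, replace $\kappa$ by a function that is close to it in $C^{l-2,\alpha}$ but is not of class $C^{l-1}$ on any interval. Solve the equation and patch the result to the old curve with a cut-off. We obtain a nearby curve which is not planar. It contains a $C^{l,\alpha}$ arc on which $\mathbf n\in C^{l-1,\alpha}$, while $\kappa$ is nowhere $C^{l-1}$.

Suppose that this curve spans an isotropic disc. By the above we may assume that $A_1\neq0$ on $I$. Along $I$ we have
$$A_1=\kappa|\partial_1w|^2\,\mathbf n^\perp,$$
where $\mathbf n^\perp\in C^{l-1,\alpha}$ is the part of $\mathbf n$ normal to the disc. In particular $A_2\cdot\mathbf n^\perp=0$, and \eqref{eq:codazzi} gives
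$$\tfrac12\partial_2|A_1|^2=A_1\cdot\partial_1A_2=-A_2\cdot\partial_1A_1=-\kappa|\partial_1w|^2A_2\cdot\partial_1\mathbf n^\perp\in C^{l-2,\alpha}(I).$$
Also by \eqref{eq:codazzi}, $\Delta^\perp A_1$ is the normal curvature applied to $\pm A_2$. Hence $\Delta|A_1|^2$ is of class $C^{l-3,\alpha}$ up to $I$. Schauder theory for the Neumann problem shows that $|A_1|^2\in C^{l-1,\alpha}$ up to $I$. But then $\kappa\in C^{l-1,\alpha}$, a contradiction.

(iii) As before, the smooth data that have a weakly conformal harmonic extension of energy at most $M$ form a closed set. Any smooth $\gamma$ can be approximated by maps $\gamma_0\circ\psi$, where $\gamma_0$ is real analytic and not constant, and $\psi$ is a smooth but nowhere analytic diffeomorphism. A conformal harmonic extension $w$ of such a map would be smooth on $\bar D$. Along a suitable arc of $\partial D$ it would take values in a regular analytic curve, with $\partial_rw$ orthogonal to this curve. This is an elliptic boundary value problem with analytic data, so $w$ would be analytic up to the arc \cite{Mo2}. This contradicts the choice of $\psi$, and the claim follows from Baire's theorem and Theorem \ref{thm2}.
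\end{proof}

\appendix
\section{Appendix}

\subsection{Almost conformal parametrisations}

The following is a version for families of Morrey's lemma on $\eps$-conformal maps, compare \cite{CM}.

\begin{lemma}\label{lemma:reparam}
Every $k$-family can be approximated, uniformly in $\W$, by $k$-families $(u_x)$ that are continuous in the Lipschitz norm. For such a family and any $\eps>0$ there are orientation preserving diffeomorphisms $\psi_x$ of $\bar D$, continuous in $x$ for the $C^\infty$ topology and fixing the third roots of unity, such that $E(u_x\circ\psi_x)\leq A(u_x)+\eps$.
\end{lemma}

\begin{proof}
For the first claim we subtract $u_*$ and approximate by maps in $C_c^\infty(D,\R^{n+1})$, using a partition of unity on $X$. We then add $u_*$ again and project to $S^n$.

For the second claim, mollification gives smooth maps $\tilde u_x:\bar D\to\R^{n+1}$ which satisfy a fixed Lipschitz bound and are as close to $u_x$ in $H^1$ as we wish. For $0<\delta<1$ the metrics $g_x=\tilde u_x^*g_{\R^{n+1}}+\delta|dz|^2$ satisfy
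$$E(\tilde u_x,g_x)\leq\mathrm{Area}(D,g_x)\leq A(\tilde u_x)+C\sqrt\delta.$$
They lie between $\delta|dz|^2$ and $C|dz|^2$, independently of the mollification. So $E(u_x,g_x)\leq A(u_x)+\eps$ if we first take $\delta$ small and then take $\tilde u_x$ close to $u_x$. Let $\psi_x:(\bar D,|dz|^2)\to(\bar D,g_x)$ be the conformal diffeomorphism that fixes the three points. It depends continuously on $g_x$ by \cite{ES}, and $E(u_x\circ\psi_x)=E(u_x,g_x)$.
\end{proof}

\subsection{The area of harmonic extensions}

The last lemma is closely related to the continuity theorem of Morse and Tompkins \cite{MT}.

\begin{lemma}\label{lemma:MT}
Let $\psi_i$ be orientation preserving diffeomorphisms of $\partial D$ that converge uniformly to $\psi$. Let $k_i:\bar D\to\R^{n+1}$ be the harmonic extension of $\gamma\circ\psi_i-\gamma\circ\psi$. If $E(k_i)$ is bounded, then $A(k_i)\to0$.
\end{lemma}

\begin{proof}
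Let $\varphi_t(z)=\arg(e^{it}-z)$. The Poisson kernel is $\frac1\pi\partial_t\varphi_t-\frac1{2\pi}$, so
$$\na k_i(z)=-\frac1\pi\int_{\partial D}\na\varphi_t(z)\,dk_i(t).$$
Divide $\partial D$ into $M\geq4$ equal arcs $I$, and let $I^*$ be the union of $I$ and its two neighbours. On the sector over $I$, the contribution of $\partial D\setminus I^*$ is at most $C_M\norm{k_i}_{L^\infty}$ by integration by parts, and this tends to zero.

Let $(V_1,V_2)$ be the contribution of $I^*$. Then
$$V_1\wedge V_2=\frac1{2\pi^2}\int_{I^*}\int_{I^*}\det(\na\varphi_t,\na\varphi_{t'})\,dk_i(t)\wedge dk_i(t').$$
For $t\neq t'$ the map $(\varphi_t,\varphi_{t'})$ is injective on $D$ minus a chord and takes values in a square of side $\pi$. So $\int_D|\det(\na\varphi_t,\na\varphi_{t'})|\leq\pi^2$, and $\int_D|V_1\wedge V_2|\leq\frac12\big(\int_{I^*}|dk_i|\big)^2$. Summing over the sectors, and using the energy bound for the mixed terms, we get
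$$\limsup_{i\to\infty}A(k_i)\leq C\sum_I|\psi(I^*)|^2\leq C\max_I|\psi(I^*)|.$$
The right-hand side tends to zero as $M\to\infty$, since $\psi$ is continuous.
\end{proof}

\end{document}
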